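\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Hard edge universality for Dirac operators]{Hard edge universality for Dirac operators on hyperbolic surfaces with a spectral gap}
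\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the law of the smallest eigenvalues of the Dirac operator on a closed hyperbolic surface of large genus, twisted by a uniformly distributed flat line bundle. The surface itself is not random: we assume only that its systole and the spectral gap of its Laplacian are bounded from below. After multiplication by an explicit factor comparable to the genus, the eigenvalues converge to the hard edge of the chiral Gaussian unitary ensemble. The same holds for twists of any fixed degree and after a bounded conformal change of the metric. We deduce that the twisted Selberg zeta function, rescaled around $1/2$, converges to a random entire function, and that on surfaces converging to the hyperbolic plane the lowest eigenspinors have Gaussian values. The main tool is the Jacobi inversion theorem, which forces the sections of a random line bundle to have a unitarily invariant value distribution.
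\end{abstract}
\maketitle

\section{Introduction}
We study the eigenvalues closest to $0$ of the Dirac operator on closed hyperbolic surfaces of large genus. Much of what is known about this spectrum comes from the Selberg trace formula, established by Bolte and Stiepan \cite{BS} for closed surfaces and by Stan \cite{Stan} for surfaces with cusps satisfying B\"ar's condition \cite{Bar}. Stan derived from it a uniform Weyl law and the convergence of the Selberg zeta function along pinching degenerations. The latter result was refined by Anghel, Moroianu and Stan \cite{AMS}. On typical surfaces of large genus $g$, Monk and Stan \cite{MS} counted the eigenvalues in windows much longer than $(\log g)^{-1/2}$.

The mean spacing between eigenvalues is far smaller, of order $1/g$. At that scale one expects the laws of random matrix theory, following Bohigas, Giannoni and Schmit \cite{BGS}. Near $0$ the chiral symmetry of the Dirac operator should select the chiral ensembles, as conjectured for gauge theories by Shuryak and Verbaarschot \cite{SV}; see also \cite[Section 4]{BS}. The closest result on surfaces is due to Marklof and Monk \cite{MM}, who extended work of Rudnick \cite{Rudnick} and Naud \cite{Naud}. They twist the Laplace and Dirac operators of a Weil--Petersson random surface by a random character, and find the random matrix number variance when first the genus tends to infinity and then the window shrinks. Such windows contain an unbounded number of eigenvalues. Universality for individual eigenvalues has recently been obtained for random regular graphs \cite{HMY,OAI,HHW}, where the graph itself is the source of randomness.

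Our main result gives the limiting joint law of the individual lowest eigenvalues of the twisted Dirac operator. Only the twist is random. The theorem holds along \emph{every} sequence of surfaces whose systole and Laplace spectral gap are bounded from below. The surfaces may be arithmetic, and they need not resemble the hyperbolic plane on large balls.

We now describe the setting and state the results.

\subsection{Random flux on expanders}
Let $X$ be a closed, connected, oriented hyperbolic surface of genus $g$. We write $d$ for its distance, $dA$ for its area form, $V=4\pi(g-1)$ for its area and $\Delta\geq0$ for its Laplacian.

\begin{definition}
Let $0<\delta<1$. A \emph{$\delta$-expander} is a pair $(X,u)$, with $u\in C^\infty(X,\RR)$, such that the systole of $X$ and the first non-zero eigenvalue of $\Delta$ are at least $\delta$, and $|u|\leq 1/\delta$. A sequence of surfaces \emph{converges to $\HH$} (in the sense of Benjamini and Schramm) if, for every $R$, the proportion of the area where the injectivity radius is less than $R$ tends to $0$.
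\end{definition}

We equip $X$ with $e^{2u}$ times the hyperbolic metric. The main case is $u=0$, but by the Ahlfors--Schwarz lemma bounded functions $u$ account for all metrics of pinched negative curvature.

Fix a spin structure and an integer $\nu\geq0$. Consider the Hermitian line bundles $E$ of degree $\nu$ with a unitary connection whose curvature is a constant multiple of $dA$. Their isomorphism classes form a principal homogeneous space under the torus $\operatorname{Hom}(\pi_1X,U(1))$, and we choose $E$ according to the invariant probability measure. For $\nu=0$ this means choosing a uniform character $\chi$ of $\pi_1X$, that is, $2g$ independent Aharonov--Bohm phases. Almost surely the Dirac operator twisted by $E$ has a kernel of dimension $\nu$. We denote its other eigenvalues by $\pm\xi_j$, where
\[
0<\xi_1\leq\xi_2\leq\cdots .
\]
Their law does not depend on the spin structure. Negative degrees reduce to positive ones by complex conjugation.

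\subsection{Hard edge universality}
Let $\cG_n$ be an $n\times(n+\nu)$ matrix of independent standard complex Gaussians, with singular values $\sigma_1\leq\dots\leq\sigma_n$. As $n\to\infty$, the numbers $\sqrt n\,\sigma_j$ converge jointly in law to a sequence $0<b_1<b_2<\cdots$, the \emph{hard edge of the chiral Gaussian unitary ensemble} of index $\nu$ \cite{Forrester,RR}. The points $b_j^2$ form the determinantal process on $(0,\infty)$ with the Bessel kernel
\[
(p,q)\mapsto\int_0^1J_\nu(2\sqrt{pt})J_\nu(2\sqrt{qt})\,dt .
\]
For $\nu=0$ one has $\PP(b_1>t)=e^{-t^2}$ \cite{Edelman}.

To define the scale, let $G$ be the Green function of $\Delta$ with mean zero, and put
\begin{align*}
h(x,y):=e^{-2\pi G(x,y)},&&
r(y):=\lim_{x\to y}\frac{h(x,y)}{\tanh (d(x,y)/2)},&&
\bar r:=\exp\Big(\frac1V\int_X\log r\,dA\Big).
\end{align*}
Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of holomorphic $1$-forms and $\gamma_0$ Euler's constant. Set
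\begin{equation}\label{scale}
\vartheta:=\frac{\bar r}{4\pi e^{\gamma_0}}\int_X
\det\Big(\int_Xh(x,z)^2\langle\omega_i(z),\omega_j(z)\rangle\,dA(z)\Big)_{i,j=1}^g\,e^{u(x)}\,dA(x).
\end{equation}

\begin{theorem}\label{main}
Fix $\delta$ and $\nu$, and let $(X,u)$ run through any sequence of $\delta$-expanders with $g\to\infty$. Then, for every $J$,
\[
(\vartheta\xi_1,\dots,\vartheta\xi_J)\longrightarrow(b_1,\dots,b_J)\qquad\text{in law}.
\]
The ratio $\vartheta/g$ lies between two positive constants depending only on $\delta$. If the surfaces converge to $\HH$, then $\vartheta\sim\frac1{4\pi}\int_Xe^udA$.
\end{theorem}

In particular, for $u=0$, $\nu=0$ and surfaces converging to $\HH$,
\begin{equation}\label{first}
\PP\big((g-1)\xi_1>t\big)\longrightarrow e^{-t^2}\qquad (t\geq0).
\end{equation}
The factor $g-1$ is the one predicted by the density $\frac V{2\pi}\xi\coth(\pi\xi)$ in the trace formula, although the proof does not use that formula.

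The limit \eqref{first} applies to the principal congruence covers of a closed arithmetic surface, by the theorems of Selberg and Jacquet--Langlands. It applies to typical covers of a fixed surface, by \cite{MNP,MP}. It also applies to typical Weil--Petersson surfaces, since these converge to $\HH$ and, for small $\delta$, are $\delta$-expanders with probability $1-O(\delta^2)-o(1)$ \cite{Mirzakhani,Monk}. For comparison, Adve and Giri \cite{AG} constructed spin surfaces of unbounded genus whose Dirac operators have a uniform gap. On an expander, Theorem \ref{main} shows that the gap for a typical twist has order exactly $1/g$.

\subsection{Gaussian eigenspinors}
Berry's random wave model \cite{Berry} predicts Gaussian values for the eigenfunctions of a chaotic system. We confirm this at the bottom of the spectrum; compare the theorem of Backhausz and Szegedy \cite{BSz} on random regular graphs. The \emph{value distribution} of sections $f_1,\dots,f_J$ of a Hermitian line bundle is the law of $(f_1(x),\dots,f_J(x))\in\CC^J$, where $x$ is a random point and the fibre at $x$ is trivialised by a uniformly random unit vector.

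\begin{theorem}\label{waves}
In Theorem \ref{main}, suppose that $u=0$ and that the surfaces converge to $\HH$. Let $\psi_1,\dots,\psi_J$ be eigenspinors of $\D^-\D^+$ with eigenvalues $\xi_1^2,\dots,\xi_J^2$, orthonormal with respect to $dA/V$. Then their value distribution with respect to $dA/V$ converges weakly, in probability, to the standard Gaussian measure on $\CC^J$.
\end{theorem}

\subsection{The Selberg zeta function near the central point}
Take $u=0$ and $\nu=0$. Let $\varepsilon$ be the $\{\pm1\}$-valued class function of the spin structure \cite{Stan}. The product over primitive oriented closed geodesics
\[
Z_{\varepsilon\chi}(s):=\prod_{\gamma}\prod_{m=0}^\infty\big(1-\varepsilon(\gamma)\chi(\gamma)e^{-l(\gamma)(s+m)}\big),\qquad \Re(s)>1,
\]
extends to an entire function, whose non-trivial zeros are $\frac12\pm i\xi_j$. Thus Theorem \ref{main} determines the statistics of the low-lying zeros in this family, in the sense of Katz and Sarnak \cite{KS}. The functions themselves also converge.

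\begin{theorem}\label{zeta}
Along any sequence of $\delta$-expanders with $u=0$ and $g\to\infty$,
\[
e^{2(g-1)z/\vartheta}\,\frac{Z_{\varepsilon\chi}(\frac12+\frac z\vartheta)}{Z_{\varepsilon\chi}(\frac12)}\longrightarrow\prod_{j=1}^\infty\Big(1+\frac{z^2}{b_j^2}\Big)
\]
in law, in the space of entire functions of $z$ with the topology of uniform convergence on compact sets.
\end{theorem}

\subsection{The method}
By Jacobi inversion, the zeros of the section of a uniform line bundle of degree $g$ form a determinantal process. This density is classical. It appears in the bosonization formula \cite{ABMNV} and in Zelditch's work on random sections \cite{Zelditch}, and its analogue on the disk was studied by Peres and Vir\'ag \cite{PV}. In Section \ref{degreeg} we show that the spectral gap makes the value distribution of the section asymptotically deterministic.

The key step is Section \ref{higher}. A uniform bundle of degree $g-1+N$ has $N$ independent sections, and prescribing $N-1$ zeros brings us back to degree $g$. Hence many of its sections share one value distribution. We prove that all of them do, and Schoenberg's theorem then shows that their joint values are Gaussian up to a scalar factor.

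It follows that $n$ random columns of the inverse Dirac operator behave, up to rescaling each column, like the columns of the inverse of $\cG_n$. In Sections \ref{inverse} and \ref{sampling} we recover the top singular values of the inverse from such a sample. The idea of sampling an inverse comes from the work of Tao and Vu \cite{TV} on matrices with independent entries. The three theorems are proved in Section \ref{applications}.

The argument relies on holomorphic sections and on the continuous distribution of the twist. It gives no information at energies away from $0$, nor on the untwisted operator of a given spin structure.

\section{The Green function and the Bergman kernel}
From now on $(X,u)$ runs through a sequence of $\delta$-expanders, and limits are taken as $g\to\infty$ unless we say otherwise. Constants $C$ depend only on $\delta$, $\nu$ and the indicated parameters. We put
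\begin{align*}
\vartheta_0:=\frac1{4\pi}\int_Xe^udA,&& d\mu:=\frac{e^udA}{4\pi\vartheta_0},
\end{align*}
so that $\mu$ is a probability measure comparable to $dA/V$. Random points, value distributions and norms $\|\cdot\|$ of sections refer to $\mu$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{S_p}$ the Schatten norm. The letters $\eta,\eta_1,\eta_2,\dots$ denote independent standard complex Gaussians, so that $\EE|\eta|^2=1$ and $\EE\log|\eta|^2=-\gamma_0$.

The Green function of the hyperbolic plane is $G_\HH(d)=-\frac1{2\pi}\log\tanh\frac d2$, which lies in $L^2(\HH)$.

\begin{lemma}\label{green}
The following hold uniformly in $x$ and $y$.
\begin{itemize}
\item[(a)] $C^{-1}\leq h(x,y)/\min(d(x,y),1)\leq C$. In particular $C^{-1}\leq r\leq C$.
\item[(b)] $\int_X G(x,y)^2dA(x)\leq C$, and
$\lim_{R\to\infty}\limsup_{g\to\infty}\sup_y\int_{d(x,y)>R}G(x,y)^2dA(x)=0$.
\item[(c)] If $\inj(y)\to\infty$, then $G(\cdot,y)-G_\HH(d(\cdot,y))\to0$ uniformly and in $L^2(dA)$. In particular $r(y)\to1$.
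\end{itemize}
\end{lemma}
\begin{proof}
Let $p_t$ and $q_t$ be the heat kernels of $X$ and $\HH$. We have $q_t(\varrho)\leq Ct^{-1}e^{-\varrho^2/8t}$ \cite[Section 7.4]{Buser}. By the bound on the systole, a ball of radius $\varrho$ in $\HH$ contains at most $Ce^\varrho$ lifts of a given point of $X$. Write $p_t(x,y)=q_t(d(x,y))+e_t(x,y)$. Then $e_t$ is a sum over all lifts of $y$ except a nearest one to a fixed lift of $x$. These lie at distance at least $\max(d(x,y),\inj(y))\geq\delta/2$. Hence, for $t\leq T$,
\begin{align*}
0\leq e_t(x,y)\leq\epsilon_T\big(\max(d(x,y),\inj(y))\big),&&\int_Xe_t(x,y)\,dA(x)\leq1,
\end{align*}
where $\epsilon_T$ is bounded and tends to $0$ at infinity. On any set, the integral of $e_t^2$ is therefore at most the supremum of $e_t$.

In particular $p_1(y,y)\leq C$. The spectral gap then gives $p_t(\cdot,y)-1/V=O(e^{-\delta t})$ for $t\geq1$, both uniformly and in $L^2(dA)$. Similarly $q_t=O(e^{-t/4})$. Integrating in $t$ we find, in both norms and for $T\geq1$,
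\[
G(\cdot,y)-G_\HH(d(\cdot,y))=\int_0^Te_t(\cdot,y)\,dt-\frac TV+O\big(e^{-\min(\delta,1/4)T}\big).
\]
Here we use that a radial function has no larger $L^2$ norm on $X$ than on $\HH$. The choice $T=1$ gives (a) and the first part of (b). The other statements follow by first choosing $T$ large.
\end{proof}

Since $h$ is bounded, $|h-1|\leq C|G|$. So if $y_1,\dots,y_n$ are independent random points, then for every $x$
\begin{equation}\label{nearone}
\EE\Big|\prod_{j=1}^nh(x,y_j)-1\Big|^2\leq\frac{C_n}V.
\end{equation}

Let $K$ be the canonical bundle, $\Pi$ the orthogonal projection of $L^2(dA;K)$ onto $H^0(K)$, and $\beta:=\sum_i|\omega_i|^2$ the Bergman density. The identity in the next lemma is well known in Arakelov theory (see \cite{JK}); we include a proof.

\begin{lemma}\label{bergman}
We have $\beta\leq C$ and
\[
-4\pi\int_XG(x,z)\beta(z)\,dA(z)=\log r(x)-\log\bar r .
\]
If the surfaces converge to $\HH$, then $\int_X|\beta-\frac1{4\pi}|\,d\mu\to0$.
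\end{lemma}
\begin{proof}
The Bergman density of a hyperbolic ball of radius $R$ at its centre is $(4\pi\tanh^2\frac R2)^{-1}$. Restricting forms to an embedded ball shows that $\beta(x)$ is at most this value for $R=\inj(x)$. The mean of $\beta$ with respect to $dA/V$ is $g/V>1/4\pi$. These two facts give the first and the last statement.

In a holomorphic coordinate in which the hyperbolic metric is $\lambda^2|dz|^2$, write $G(x,y)=-\frac1{2\pi}\log|x-y|+F(x,y)$ with $F$ smooth. Then $\partial_x\partial_{\bar x}F=\lambda(x)^2/4V$, and likewise in $y$. The orthogonal complement of $H^0(K)$ consists of the forms $\partial f$. Solving for $f$ by means of $G$ gives Schiffer's formula: the kernel of $\Pi$ is $-4\partial_x\partial_{\bar y}F$. On the diagonal this equals $\lambda^2\beta$. Therefore
\[
\partial\bar\partial\,[F(x,x)]=\frac{\lambda^2}{2V}-\frac{\lambda^2\beta}2 .
\]
Now $\log r=\log2-2\pi F(x,x)-\log\lambda$ and $\Delta\log\lambda=-1$. It follows that $\Delta\log r=-4\pi(\beta-g/V)$, and it remains to apply the Green operator.
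\end{proof}

\section{Random line bundles of degree $g$}\label{degreeg}
Every holomorphic line bundle carries a Hermitian metric whose curvature is a constant multiple of $dA$. It is unique up to a constant factor, and we always use it. On $\cO(y)$ it is the metric in which the canonical section $1_y$ has norm $h(\cdot,y)$. A random element of $\Pic^k(X)$ is called \emph{uniform} if its law is translation invariant.

Let $M$ be uniform in $\Pic^g(X)$. By the Jacobi inversion theorem, the map $(z_1,\dots,z_g)\mapsto\cO(z_1+\dots+z_g)$ is generically $g!$-to-one onto $\Pic^g(X)$. In flat coordinates its complex Jacobian is $\det(\omega_i(z_j))$. Hence $M$ almost surely has exactly one non-zero section $s$ up to scalars, and the zeros of $s$, in random order, have density
\[
\frac1{g!}\,\big|\det(\omega_i(z_j))\big|^2
\]
with respect to $dA^{\otimes g}$. We normalise $s$ by $\int_X\log|s|\,dA=0$. Then
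\begin{align*}
|s(x)|=\prod_{j=1}^gh(x,z_j),&&\Phi(x):=\log|s(x)|^2=\sum_{j=1}^g\varphi_x(z_j),&&\varphi_x:=-4\pi G(x,\cdot).
\end{align*}
For a function $a$, let $T[a]:=\Pi a\Pi$, acting on $H^0(K)$. Expanding the determinants gives
\begin{equation}\label{andreief}
\EE\prod_{j=1}^ga(z_j)=\det T[a].
\end{equation}
Consequently, for real $f$, the sum $\sum_jf(z_j)$ has mean $\int f\beta\,dA$, and
\begin{equation}\label{variance}
\Var\sum_jf(z_j)=\int_Xf^2\beta\,dA-\|T[f]\|_{S_2}^2\leq C\int_Xf^2dA.
\end{equation}
By Lemma \ref{bergman} and \eqref{andreief},
\begin{align}\label{meanPhi}
\EE\,\Phi(x)=\log r(x)-\log\bar r,&&\vartheta=e^{-\gamma_0}\,\bar r\,\vartheta_0\,\EE\|s\|^2 .
\end{align}

\subsection{Moments and self-averaging}
\begin{proposition}\label{moments}
For every $p>-2$ and every $x\in X$ we have $\EE|s(x)|^p\leq C_p$.
\end{proposition}
\begin{proof}
Write $h=h(x,\cdot)$. A positive matrix $T$ satisfies $\det T\leq\exp\tr(T-I)$, so
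\[
\log\EE|s(x)|^p\leq\int_X(h^p-1-p\log h)\beta\,dA+\frac p2\,\EE\,\Phi(x).
\]
The last term is bounded by \eqref{meanPhi}. By Lemma \ref{green}, the integrand is at most $C_pG^2$ outside the unit ball around $x$, and its integral over that ball is bounded because $p>-2$.
\end{proof}

Let $x$ be a random point independent of $M$. The laws of the pairs $(r(x),|s(x)|)$ are tight in $(0,\infty)^2$. It suffices to prove our theorems along a subsequence of any given subsequence. \emph{We therefore assume from now on that $(r(x),|s(x)|)$ converges in law to a pair $(r_\infty,s_\infty)$.} Put
\begin{align*}
\kappa:=\EE\, s_\infty^2=\lim\EE\|s\|^2,&&\rho:=\text{the law of }\frac{s_\infty}{r_\infty\sqrt\kappa}.
\end{align*}
By Proposition \ref{moments}, $\rho$ has finite moments of all orders $p>-2$. In particular
\begin{equation}\label{smallball}
\rho([0,t])\leq Ct^{3/2}.
\end{equation}

\begin{proposition}\label{selfaverage}
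In probability, $\|s\|^2\to\kappa$ and the image of $\mu$ under $|s|/(r\|s\|)$ converges weakly to $\rho$.
\end{proposition}
\begin{proof}
We claim that for every real $t$ and all deterministic functions $\alpha$ with $|\alpha|\leq1$,
\begin{equation}\label{varzero}
\Var\int_X\alpha\,e^{it\Phi}\,d\mu\longrightarrow0 .
\end{equation}
Taking $\alpha=e^{it'r}$, this shows that the image of $\mu$ under $(r,|s|)$ converges in probability to the law of $(r_\infty,s_\infty)$. Since $\EE\int|s|^4d\mu\leq C$, both statements follow.

By \eqref{variance} and Lemma \ref{green}(b), it is enough to prove \eqref{varzero} with $\varphi_x$ replaced by its restriction to the ball $B=B(x,R)$, for fixed $R$. The mean of the discarded part is absorbed into $\alpha$. Pairs of points with $d(x,x')\leq2R$ have measure $O_R(1/V)$. For any other pair, let $B'=B(x',R)$, $a=\exp(it\varphi_x\one_B)$ and $a'=\exp(-it\varphi_{x'}\one_{B'})$. The covariance to be estimated is $\det T[aa']-\det(T[a]T[a'])$. Since $(a-1)(a'-1)=0$,
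\[
T[aa']-T[a]T[a']=-\Pi(a-1)\Pi(a'-1)\Pi .
\]
For contractions $T,T'$ one has $|\det T-\det T'|\leq\|T-T'\|_{S_1}$, as is seen by differentiating along the segment joining them. The covariance is therefore at most
\[
4\,\|\Pi\one_B\|_{S_2}\|\one_B\Pi\one_{B'}\|_{S_2}\leq C_R\|\one_B\Pi\one_{B'}\|_{S_2}.
\]
Finally, $\iint\|\one_B\Pi\one_{B'}\|_{S_2}^2\,d\mu(x)\,d\mu(x')\leq C_RV^{-2}\|\Pi\|_{S_2}^2=C_R\,g/V^2\to0$.
\end{proof}

\subsection{Surfaces converging to the hyperbolic plane}
The computation on the disk in the next proof is that of Peres and Vir\'ag \cite{PV}.

\begin{proposition}\label{plane}
If the surfaces converge to $\HH$, then $\bar r\to1$, $r_\infty=1$, $\kappa=e^{\gamma_0}$, and $\rho$ is the law of $|\eta|$.
\end{proposition}
\begin{proof}
By Lemma \ref{green}, $r\to1$ boundedly in measure. Hence $r_\infty=1$, $\bar r\to1$, and $\EE\,\Phi(x)\to0$ in measure.

Fix $R<R'$, suppose that $\inj(x)\geq R'$, and let $B\subset B'$ be the balls of radii $R$ and $R'$ around $x$. Let $\Pi'$ and $\beta'$ be the Bergman projection and density of $B'$. The operator $\one_{B'}\Pi\one_{B'}$ is a positive contraction whose range consists of forms holomorphic on $B'$, so it is at most $\Pi'$. Therefore
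\[
\|\one_B(\Pi'-\Pi)\one_B\|_{S_1}=\int_B(\beta'-\beta)\,dA.
\]
As $R'\to\infty$, the kernel of $\Pi'$ converges uniformly on $B$ to the Bergman kernel of $\HH$, whose density is $1/4\pi$; the same inequality shows that the convergence holds in trace norm. By Lemma \ref{bergman}, for $x$ outside a set of measure $o(1)$, the operator $\one_B\Pi\one_B$ thus converges in trace norm to its counterpart on $\HH$.

Put $f=\one_B\log\tanh^2(d(x,\cdot)/2)$. By \eqref{andreief}, the characteristic function of $\sum_jf(z_j)$ is $\det(I+(e^{itf}-1)\one_B\Pi\one_B)$. On the unit disk, the forms $w^{k-1}dw$, $k\geq1$, diagonalise Toeplitz operators with radial symbols. So $\sum_jf(z_j)$ converges in law, together with its mean, to
\[
\sum_{k\geq1}\one_{\{U_k<\tanh^2(R/2)\}}\log U_k ,
\]
where the $U_k$ are independent with densities $kv^{k-1}$ on $(0,1)$. Now centre these sums and let $R\to\infty$, using \eqref{variance} and Lemma \ref{green}(c). We find that $\log s_\infty^2$ has the law of $\sum_k(\log U_k+1/k)$. Its characteristic function is
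\[
\prod_{k\geq1}\frac{e^{it/k}}{1+it/k}=e^{i\gamma_0t}\,\Gamma(1+it),
\]
which is that of $\gamma_0+\log|\eta|^2$.
\end{proof}

\section{Unitary invariance of the sections}\label{higher}
We return to arbitrary expanders. For $c,e\in\CC^N$ write $c\cdot e=\sum_lc_le_l$. The following lemma uses only that $\rho$ has moments of all positive orders and satisfies \eqref{smallball}.

\begin{lemma}\label{rigidity}
Let $m$ be a probability measure on $\CC^N$. Call a unit vector $c$ \emph{good} if $|c\cdot e|$ has law $\rho$ when $e$ has law $m$. Suppose that any $N-1$ vectors in $\supp m$ are annihilated by some good vector. Then every unit vector is good.
\end{lemma}
\begin{proof}
Goodness is a closed condition which depends only on the complex line through $c$. The support of $m$ spans $\CC^N$: otherwise a good vector would annihilate it, whereas $\rho(\{0\})=0$. Choose a basis in $\supp m$. The lines through the vectors of the dual basis are good, so $m$ has moments of all orders.

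We prove by descending induction on $j$ that every line annihilating $j$ independent vectors of $\supp m$ is good. For $j=N-1$ this is the hypothesis, and for $j=0$ it is the conclusion. Assume it for $j+1$. Let $P$ be a two-dimensional subspace of the annihilator of independent vectors $e^1,\dots,e^j\in\supp m$. We must show that all lines in $P$ are good.

Let $|e|_P$ be the norm of the functional $c\mapsto c\cdot e$ on $P$. If $e\in\supp m$ and $|e|_P\neq0$, the kernel of this functional is a line $\ell(e)\subset P$. Such an $e$ is independent of $e^1,\dots,e^j$, so $\ell(e)$ is good. Let $F$ be the closure of the set of these lines in the projective line of $P$. All lines in $F$ are good, and for a unit vector $c\in P$
\begin{equation}\label{angle}
|c\cdot e|=|e|_P\,\sin\angle(c,\ell(e)).
\end{equation}

Since $\supp m$ spans $\CC^N$, the set $\{0<|e|_P\leq R\}$ has positive measure for some $R$. Push the restriction of $m$ to this set forward by $\ell$. We obtain a non-zero measure on $F$. By \eqref{angle} and \eqref{smallball}, it gives mass at most $C(R\epsilon)^{3/2}$ to any ball of radius $\epsilon$ centred in $F$. Hence $F$ has Hausdorff dimension at least $3/2$. The zero set of a non-zero real analytic function on the two-sphere has dimension at most $1$. Consequently the identities
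\[
\int|c\cdot e|^{2k}\,dm(e)=a_k,\qquad a_k:=\int t^{2k}\,d\rho(t),\qquad k\geq1,
\]
which hold on $F$, hold for all unit vectors $c\in P$. Averaging over $c$ gives
\[
\int|e|_P^{2k}\,dm(e)=(k+1)a_k .
\]
Suppose that some line does not belong to $F$, and let $c\in P$ be a unit vector orthogonal to it. By \eqref{angle} there is $q<1$ with $|c\cdot e|\leq q|e|_P$ on $\supp m$. Then $a_k\leq q^{2k}(k+1)a_k$, which is false for large $k$. So $F$ contains every line of $P$.
\end{proof}

Fix $N\geq1$ and let $M$ be uniform in $\Pic^{g-1+N}(X)$. Almost surely $H^0(M)$ has dimension $N$. Choose an orthonormal basis $s_1,\dots,s_N$, depending measurably on $M$. Let $m_M$ be the value distribution of $(s_1/r,\dots,s_N/r)$.

\begin{proposition}\label{gaussian}
There is a positive random variable $\tau$, whose law does not depend on $N$, such that $m_M$ converges weakly, in probability, to the law of $\tau\cdot(\eta_1,\dots,\eta_N)$, with $\tau$ independent of the $\eta_j$. The law of $\tau|\eta|$ is $\rho$. If the surfaces converge to $\HH$, then $\tau=1$.
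\end{proposition}
\begin{proof}
Let $p_1,\dots,p_{N-1}$ be independent random points. The bundle $M(-p_1-\dots-p_{N-1})$ is uniform in $\Pic^g(X)$ and independent of these points. If $s$ is its normalised section, then the section of $M$ vanishing at the $p_i$ has pointwise norm proportional to $|s|\prod_ih(\cdot,p_i)$. By \eqref{nearone} and Proposition \ref{moments}, this function differs from $|s|$ by $o(1)$ in $L^2(\mu)$, in probability. Write this section, scaled to norm $1$, as $\sum_lc_ls_l$. The unit vector $c$ annihilates the values of $(s_1,\dots,s_N)$ at the $p_i$. By Proposition \ref{selfaverage}, the law of $|c\cdot e|$ under $m_M$ tends to $\rho$ in probability.

Let $\mathfrak d(M)$ be the average over $p_1,\dots,p_{N-1}$ of the bounded Lipschitz distance between this law and $\rho$. We have shown that $\EE\,\mathfrak d(M)\to0$. Take any deterministic choice of bundles, along a subsequence, with $\mathfrak d(M)\to0$. The measures $m_M$ have bounded second moments; let $m$ be one of their weak limits.

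Let $e^1,\dots,e^{N-1}\in\supp m$. Any fixed neighbourhoods of these vectors have $m_M$-measure bounded from below. We can therefore choose points $p_i$, with trivialisations of the fibres, at which the values of $(s_l/r)_l$ tend to $e^i$, and for which the law of $|c\cdot e|$ under $m_M$ tends to $\rho$. Any limit of the vectors $c$ annihilates the $e^i$ and is good for $m$. By Lemma \ref{rigidity}, all unit vectors are good.

Since $m$ is invariant under multiplication by phases, it follows that
\[
\int e^{i\Re(c\cdot e)}\,dm(e)=f(|c|),\qquad f(t):=\int J_0(tv)\,d\rho(v).
\]
This determines $m$, so $m_M\to m$ in probability. The function $f$ does not depend on $N$, and $f(|c|)$ is positive definite on $\CC^N$ for every $N$. Schoenberg's theorem \cite{Schoenberg} states that such a continuous function has the form $f(t)=\EE\,e^{-\tau^2t^2/4}$ for a random variable $\tau\geq0$. Thus $m$ is the law of $\tau\cdot(\eta_1,\dots,\eta_N)$, and $\tau>0$ because $\rho(\{0\})=0$. The last statement follows from Proposition \ref{plane}.
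\end{proof}

\section{The inverse of the Dirac operator}\label{inverse}
The spin structure is a square root $K^{1/2}$ of $K$, and the twisted positive spinors are the sections of $L:=K^{1/2}\otimes E$. This holomorphic bundle is uniform in $\Pic^{g-1+\nu}(X)$, and its metric has constant curvature. For the hyperbolic metric, $\D^+=\sqrt2\,\bar\partial_L$. By conformal covariance \cite{Hitchin}, the Dirac operator of the metric changed by $e^{2u}$ is unitarily equivalent to $e^{-u}\D$ acting on $L^2(\mu)$. Hence the operator
\[
\cD:=\vartheta_0e^{-u}\D^+:L^2(\mu;L)\longrightarrow L^2(\mu;L\otimes\bar K)
\]
has non-zero singular values $\vartheta_0\xi_j$. Almost surely it is onto, and its kernel $H^0(L)$ has dimension $\nu$. Let $P_0$ be the orthogonal projection onto this kernel, and let $\cK$ be the right inverse of $\cD$ with range orthogonal to it. The singular values of $\cK$ are $(\vartheta_0\xi_j)^{-1}$.

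By a \emph{Cauchy kernel} we mean a kernel $a(x,y)$ such that $\D^+_xa(x,y)=4\pi\delta_y$ for all $y$, with $\delta_y$ taken with respect to $dA$. Thus $a_y:=a(\cdot,y)$ is a meromorphic section of $L$ with one simple pole at $y$, where $|a(x,y)|\sim2/d(x,y)$. Here and below we trivialise the fibre at $y$ by a unit vector. We remove the singularity by setting
\begin{align}\label{tilde}
\tilde a(x,y):=h(x,y)\,a(x,y),&&\text{so that}&&\lim_{x\to y}|\tilde a(x,y)|=r(y).
\end{align}
Let $\cA$ and $\tilde\cA$ be the operators with kernels $a$ and $\tilde a$ with respect to $\mu$. Our normalisations give $\cD\cA=I$, and so $\cK=(I-P_0)\cA$.

The entries of a Cauchy kernel have heavy tails. The next proposition shows that these tails come from a single common factor.

\begin{proposition}\label{kernel}
For large $g$ there are a Cauchy kernel $a$ and a random variable $\Lambda>0$ such that $\EE\Lambda\leq C$ and
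\[
\EE\big(|\tilde a(x,y)|/\Lambda\big)^p\leq C_p\qquad\text{for all }x\neq y\text{ and }p\geq1 .
\]
\end{proposition}
\begin{proof}
Suppose first that $\nu=0$. Then the Cauchy kernel is unique. It is the Szeg\H o kernel, a meromorphic section of $L\boxtimes KL^{-1}$ with a simple pole along the diagonal \cite{Fay}. Let $s_y$ and $s'_x$ be the normalised sections of $L(y)$ and $KL^{-1}(x)$. For fixed $x$ and $y$, each of these two bundles is uniform in $\Pic^g(X)$. By \eqref{tilde},
\begin{equation}\label{twoways}
|\tilde a(x,y)|=\frac{r(y)}{|s_y(y)|}\,|s_y(x)|=\frac{r(x)}{|s'_x(x)|}\,|s'_x(y)| .
\end{equation}
Put $\Lambda(y):=r(y)/|s_y(y)|$. It is the geometric mean of $|\tilde a(\cdot,y)|$ with respect to $dA/V$. Let $\Lambda$ be the geometric mean of $|\tilde a|$ in both variables. Jensen's inequality and Proposition \ref{moments}, with $p=-1$, give $\EE\Lambda\leq\sup_y\EE\Lambda(y)\leq C$. The second expression in \eqref{twoways} shows that
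\[
\frac{\Lambda(y)}\Lambda=\exp\Big(\frac1V\int_X\log|s'_x(y)|\,dA(x)\Big).
\]
By Jensen's inequality again, $\EE(\Lambda(y)/\Lambda)^p\leq\sup_x\EE|s'_x(y)|^p\leq C_p$. Since $|\tilde a(x,y)|/\Lambda=|s_y(x)|\,\Lambda(y)/\Lambda$, the Cauchy--Schwarz inequality concludes this case.

For $\nu>0$, fix points $p_1,p_2$ at distance at least $1$, and put $w_i=h(\cdot,p_i)^\nu$. The bundle $L(-\nu p_i)$ is uniform in $\Pic^{g-1}(X)$. Let $k_i$ be its Szeg\H o kernel and $\Lambda_i$ the variable constructed above. For $y\neq p_i$, the expression $a_i(x,y):=k_i(x,y)1_{p_i}(x)^\nu/1_{p_i}(y)^\nu$ is a Cauchy kernel for $L$, of norm $|k_i(x,y)|w_i(x)/w_i(y)$. So is the convex combination
\[
a(x,y):=\frac{w_1(y)a_1(x,y)+w_2(y)a_2(x,y)}{w_1(y)+w_2(y)} .
\]
By Lemma \ref{green}(a), $w_1+w_2$ is bounded above and below. Hence $|a|\leq C(|k_1|+|k_2|)$, and we may take $\Lambda=\Lambda_1+\Lambda_2$.
\end{proof}

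We fix this kernel and put $\tilde\cK:=(I-P_0)\tilde\cA$. By Proposition \ref{kernel},
\begin{equation}\label{tight}
\text{the random variables }\iint|\tilde a|^4\,d\mu\,d\mu\text{ are tight.}
\end{equation}

\begin{lemma}\label{remainder}
We have $\cK-\tilde\cK=R_1+R_2$, where
\begin{align*}
\EE\|R_1/\Lambda\|_{S_2}^2\leq CV^{-1},&&\EE\|R_2/\Lambda\|_{S_4}^4\leq CV^{-3}.
\end{align*}
In particular $\|\cK-\tilde\cK\|\to0$ in probability.
\end{lemma}
\begin{proof}
The factor $I-P_0$ does not increase Schatten norms, so we consider $\cA-\tilde\cA$, whose kernel is $\tilde a\,(h^{-1}-1)$. Split it into the parts where $d\geq1$ and $d<1$. On the first part $|h^{-1}-1|\leq C|G|$, and Lemma \ref{green}(b) gives the first estimate.

On the second part $|h^{-1}-1|\leq Ck$, where $k:=\one_{\{d<1\}}/d$. Write the fourth power of the $S_4$ norm as an integral over four points, and apply H\"older's inequality to the four factors $|\tilde a|/\Lambda$. The expectation is at most
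\[
\frac C{V^4}\iint\Big(\int_Xk(x,y)k(x',y)\,dA(y)\Big)^2dA(x)\,dA(x').
\]
The inner integral vanishes for $d(x,x')\geq2$, and is otherwise at most $C(1+|\log d(x,x')|)$. So the double integral is $O(V)$.
\end{proof}

\section{Sampling the inverse}\label{sampling}
Put $v_y:=(I-P_0)\tilde a(\cdot,y)$. Let $y_1,\dots,y_n$ be independent random points, independent of $L$, and consider
\begin{align*}
Q:=\tilde\cK\tilde\cK^*=\int_Xv_y\otimes v_y^*\,d\mu(y),&&Q_n:=\frac1n\sum_{j=1}^nv_{y_j}\otimes v_{y_j}^* .
\end{align*}
The operator $Q_n$ is an empirical mean. Its variance conditionally on $L$ satisfies
\begin{equation}\label{empirical}
\EE\big(\|Q_n-Q\|_{S_2}^2+|\tr Q_n-\tr Q|^2\,\big|\,L\big)\leq\frac2n\iint|\tilde a|^4\,d\mu\,d\mu .
\end{equation}
By \eqref{tight}, $Q_n$ approximates $Q$ in probability as $n\to\infty$, uniformly in $g$. We can therefore let $g\to\infty$ first.

\subsection{A fixed number of columns}
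Let $\tau_1,\dots,\tau_n$ be independent copies of $\tau$, independent of $\cG_n$. Write $\cG_n^+=\cG_n^*(\cG_n\cG_n^*)^{-1}$, and define
\[
W_n:=\frac1n\,\cG_n^+\diag(\tau_1^{-2},\dots,\tau_n^{-2})\,(\cG_n^+)^* .
\]

\begin{proposition}\label{columns}
Fix $n$. There are orthonormal sections $f_1,\dots,f_{n+\nu}\in L^2(\mu;L)$, spanning a space $\cH$, and a positive operator $Q_n'$ with range in $\cH$, such that:
\begin{itemize}
\item[(a)] $\|Q_n-Q_n'\|_{S_1}\to0$ in probability;
\item[(b)] the matrix of $Q_n'$ in the basis $(f_l)$ converges in law to $W_n$;
\item[(c)] the value distribution of $(f_l/r)_l$ converges in probability to the law of $\tau\cdot(\eta_1,\dots,\eta_{n+\nu})$.
\end{itemize}
\end{proposition}
\begin{proof}
The bundle $M:=L(y_1+\dots+y_n)$ is uniform in $\Pic^{g-1+n+\nu}(X)$, and it is \emph{independent} of $(y_1,\dots,y_n)$. Put $H:=\prod_jh(\cdot,y_j)$. A holomorphic section of $M$ is a meromorphic section $f$ of $L$ with at most simple poles at the $y_j$, and its pointwise norm in $M$ is $H|f|$. So $f\mapsto Hf$ maps $H^0(M)$ isometrically onto a subspace $\cH\subset L^2(\mu;L)$, and it preserves pointwise inner products. Let $(f_l)$ be the image of the basis $(s_l)$ from Section \ref{higher}. Then (c) is Proposition \ref{gaussian}.

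The space $\cH$ contains the sections $Ha_{y_j}$ and the subspace $H\cdot H^0(L)$. Let $P_0'$ be the orthogonal projection onto this subspace, and set
\begin{align*}
v_j':=(I-P_0')Ha_{y_j},&&Q_n':=\frac1n\sum_{j=1}^nv_j'\otimes v_j'^* .
\end{align*}
We have $Ha_{y_j}=\tilde a(\cdot,y_j)\prod_{i\neq j}h(\cdot,y_i)$. Apply \eqref{nearone} conditionally on $L$ and $y_j$, and use \eqref{tight}. This gives $\|Ha_{y_j}-\tilde a(\cdot,y_j)\|\to0$ in probability. Applying \eqref{nearone} conditionally on $L$ gives $\|(H-1)P_0\|_{S_2}\to0$, and hence $\|P_0'-P_0\|\to0$. Thus $\|v_j'-v_{y_j}\|\to0$ in probability, which proves (a).

Let $B$ be the $n\times(n+\nu)$ matrix with entries $s_l(y_j)/r(y_j)$, each fibre being trivialised by an independent uniform unit vector. Conditionally on $M$, its rows are independent with law $m_M$. By Proposition \ref{gaussian}, $B$ converges in law to $\diag(\tau_j)\,\cG_n$.

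Regard $B$ as the evaluation map $\cH\to\CC^n$. Its kernel is $H\cdot H^0(L)$, so $B$ has rank $n$. By \eqref{tilde}, it sends $Ha_{y_j}$ to $d_j$ times the $j$-th coordinate vector, where $|d_j|=\prod_{i\neq j}h(y_j,y_i)\to1$ in probability. Hence $v_j'$ is $d_j$ times the $j$-th column of $B^+=B^*(BB^*)^{-1}$, and
\[
Q_n'=\frac1nB^+\diag(|d_j|^2)(B^+)^* .
\]
Since $(\diag(\tau_j)\,\cG_n)^+=\cG_n^+\diag(\tau_j^{-1})$, statement (b) follows.
\end{proof}

\subsection{Letting the number of columns grow}
For a positive trace class operator $T$, let $\lambda(T)\in\ell^1$ be its decreasing sequence of eigenvalues, completed by zeros. On non-negative sequences, the distance $\|\lambda-\lambda'\|_\infty+|\sum\lambda_j-\sum\lambda_j'|$ induces the topology of $\ell^1$. We use this distance below.

\begin{proposition}\label{spectrum}
The constant $c_*:=(\EE\,\tau^{-2})^{1/2}$ is finite. The sequences $\lambda(W_n)$, as $n\to\infty$, and $\lambda(Q)$, as $g\to\infty$, both converge in law in $\ell^1$ to $(c_*^2\,b_j^{-2})_{j\geq1}$.
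\end{proposition}
\begin{proof}
Let $\Xi_n:=\diag\big((n\sigma_j^2)^{-1}\big)$, where the $\sigma_j$ are the singular values of $\cG_n$. Delete $J$ rows of $\cG_n$ to get a matrix $\cG'$. By Cauchy interlacing and the formula for the mean of an inverse complex Wishart matrix,
\[
\EE\sum_{j>J}\frac1{n\sigma_j^2}\leq\frac1n\,\EE\tr(\cG'\cG'^*)^{-1}=\frac{n-J}{n(J+\nu)}\leq\frac1J .
\]
Hence $\sum_jb_j^{-2}<\infty$ almost surely, and $\lambda(\Xi_n)\to(b_j^{-2})_j$ in law in $\ell^1$.

Put $w:=\diag(\tau_j^{-2})$ and $\bar w:=\frac1n\tr w$. By the singular value decomposition of $\cG_n$, the non-zero spectrum of $W_n$ is that of $\Xi_n^{1/2}U^*wU\,\Xi_n^{1/2}$, where $U$ is Haar distributed in $U(n)$ and independent of $\Xi_n$ and $w$. Conditionally on $w$, each entry of $U^*wU-\bar wI$ has second moment at most $\tr(w^2)/(n^2-1)$. So the Hilbert--Schmidt norm and the trace of
\[
\Xi_n^{1/2}U^*wU\,\Xi_n^{1/2}-\bar w\,\Xi_n
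\]
both have conditional second moment at most $(\tr\Xi_n)^2\tr(w^2)/(n^2-1)$. If $c_*<\infty$, then $\bar w\to c_*^2$ and $\tr(w^2)/n^2\leq\bar w\max_j\tau_j^{-2}/n\to0$ almost surely. This proves the statement on $W_n$ in that case.

The same argument applies with $\tau_j^{-2}$ replaced by $\min(\tau_j^{-2},R)$, which decreases the trace. If $c_*=\infty$, letting $R\to\infty$ shows that $\tr W_n\to\infty$ in probability. But $\tr W_n$ is the limit in law of $\tr Q_n$, and $\EE(\tr Q_n\mid L)=\tr Q$ is tight by \eqref{tight}. So the variables $\tr W_n$ are tight, and $c_*<\infty$.

Finally, for fixed $n$ we have $\lambda(Q_n)\to\lambda(W_n)$ in law by Proposition \ref{columns}. By \eqref{empirical} and Weyl's inequality, the distance between $\lambda(Q_n)$ and $\lambda(Q)$ tends to $0$ in probability as $n\to\infty$, uniformly in $g$. The statement on $Q$ follows.
\end{proof}

\subsection{The scale}
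We identify $c_*$ by computing the norm of a row of the Szeg\H o kernel in two ways.

\begin{proposition}\label{constant}
The ratio $\vartheta/\vartheta_0$ converges to $c_*$.
\end{proposition}
\begin{proof}
Neither quantity depends on $\nu$, so we take $\nu=0$. Let $x$ be a further independent random point, and let $Q(x,x)=\int|\tilde a(x,y)|^2d\mu(y)$ be the diagonal of the kernel of $Q$. By \eqref{twoways} and Proposition \ref{selfaverage},
\[
\frac{Q(x,x)}{r(x)^2}=\frac{\|s_x'\|^2}{|s_x'(x)|^2}\longrightarrow\frac\kappa{s_\infty^2}\qquad\text{in law}.
\]
On the other hand, conditionally on $L$, the mean square of $Q_n(x,x)-Q(x,x)$ is at most $\frac1n\iint|\tilde a|^4d\mu\,d\mu$. By Proposition \ref{columns}, for fixed $n$ the variable $Q_n(x,x)/r(x)^2$ converges in law to $\tau^2\sum_j\lambda_j(W_n)|\eta_j|^2$, with $\tau$, $W_n$ and the $\eta_j$ independent. As $n\to\infty$, this tends to $c_*^2\tau^2\sum_jb_j^{-2}|\eta_j|^2$.

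The last sum is the limit in law of $\frac1n|\cG_n^{-1}(\eta_1,\dots,\eta_n)^t|^2$. By unitary invariance it has the law of the squared norm of a column of $\cG_n^{-1}$. That norm is the reciprocal of the distance from one row of $\cG_n$ to the span of the others, so the sum has the law of $|\eta|^{-2}$. Together with Proposition \ref{gaussian}, this gives two identities in law:
\begin{align*}
\frac\kappa{s_\infty^2}\overset{\text{law}}=\frac{c_*^2\tau^2}{|\eta|^2},&&
\frac{s_\infty^2}{\kappa r_\infty^2}\overset{\text{law}}=\tau^2|\eta|^2 .
\end{align*}
All the variables here have integrable logarithms. Taking expected logarithms and subtracting eliminates $\tau$:
\[
\log c_*=\log\kappa-\gamma_0+\EE\log r_\infty-\EE\log s_\infty^2 .
\]
By \eqref{meanPhi} and uniform integrability, $\log\bar r=\int(\log r-\EE\,\Phi)\,d\mu$ converges to $\EE\log r_\infty-\EE\log s_\infty^2$. The formula for $\vartheta$ in \eqref{meanPhi} finishes the proof.
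\end{proof}

\section{Applications}\label{applications}
\subsection{Hard edge universality}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{remainder}, the singular values $(\vartheta_0\xi_j)^{-1}$ of $\cK$ differ from the numbers $\lambda_j(Q)^{1/2}$ by $o(1)$ in probability. By Proposition \ref{spectrum}, the first $J$ of them converge jointly in law to $(c_*/b_j)_{j\leq J}$. Proposition \ref{constant} now gives $(\vartheta\xi_j)_{j\leq J}\to(b_j)_{j\leq J}$. This limit does not depend on the subsequence chosen in Section \ref{degreeg}, so the whole sequence converges.

We have $\EE\|s\|^2\leq C$ by Proposition \ref{moments}, and $\EE\|s\|^2\geq C^{-1}$ by Jensen's inequality and \eqref{meanPhi}. Since $\bar r$ and $\vartheta_0/g$ are also bounded above and below, so is $\vartheta/g$. If the surfaces converge to $\HH$, then $\vartheta/\vartheta_0\to1$ by Proposition \ref{plane} and \eqref{meanPhi}.
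\end{proof}

\subsection{Gaussian eigenspinors}
\begin{proof}[Proof of Theorem \ref{waves}]
We have $\psi_j=(\vartheta_0\xi_j)^2\cK\cK^*\psi_j$, and $Q_n'$ has range in $\cH$. Hence
\[
\operatorname{dist}(\psi_j,\cH)\leq(\vartheta_0\xi_j)^2\,\|\cK\cK^*-Q_n'\| .
\]
The first factor is tight by Theorem \ref{main}. The second is controlled by Lemma \ref{remainder}, by \eqref{empirical} and by Proposition \ref{columns}(a). Given $\epsilon>0$, we can therefore fix $n$ so that, for large $g$ and with probability at least $1-\epsilon$, the tuple $(\psi_j)_{j\leq J}$ is within $\epsilon$ in $L^2(\mu)$ of an orthonormal tuple in $\cH$. The two value distributions are then within $\epsilon$ in the bounded Lipschitz distance.

The value distribution of the tuple in $\cH$ is the image of that of $(f_l)$ under a matrix with orthonormal rows. Such a map is $1$-Lipschitz and sends the standard Gaussian measure to the standard Gaussian measure. Since $\tau=1$ and $r\to1$ in measure, Proposition \ref{columns}(c) concludes the proof.
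\end{proof}

\subsection{The Selberg zeta function near the central point}
Write $Z=Z_{\varepsilon\chi}$. The trace formula for the Dirac operator holds for every unitary multiplier system \cite{BS,Hejhal}. Applied to a difference of resolvents, as in \cite[Section 6.4]{Stan}, it gives the identity of meromorphic functions
\begin{equation}\label{trace}
\frac1{2w}\frac{Z'}Z\Big(\frac12+w\Big)-\frac12\frac{Z'}Z\Big(\frac32\Big)
=\sum_{j\geq1}\Big(\frac1{\xi_j^2+w^2}-\frac1{\xi_j^2+1}\Big)-(g-1)I(w).
\end{equation}
Here, for $\Re(w)>0$,
\[
I(w):=\int_\RR\xi\coth(\pi\xi)\Big(\frac1{\xi^2+w^2}-\frac1{\xi^2+1}\Big)d\xi
=\frac1w-2\frac{\Gamma'}\Gamma(1+w)+1-2\gamma_0,
\]
by Binet's second formula for $\Gamma'/\Gamma$.

\begin{proof}[Proof of Theorem \ref{zeta}]
The surface has a $1$-dense set of at most $Cg$ points. Each closed geodesic of length at most $\varrho$ is freely homotopic to a loop of length at most $\varrho+2$ based at one of them. So there are at most $Cge^\varrho$ such geodesics, and the Euler product shows that $Z'/Z=O(g)$ at $3/2$ and at $5/2$. Taking $w=2$ in \eqref{trace} gives $\sum_j(1+\xi_j^2)^{-2}\leq Cg$. In particular, the number $J_0$ of indices with $\xi_j\leq1$ is at most $Cg$. For $|w|\leq1/2$, identity \eqref{trace} now reads
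\[
\frac1{2w}\frac{Z'}Z\Big(\frac12+w\Big)=\sum_{j\leq J_0}\frac1{\xi_j^2+w^2}-\frac{g-1}w+O(g),
\]
with a holomorphic error term. Multiplying by $2w$ and integrating from $0$, we obtain
\begin{equation}\label{product}
e^{2(g-1)w}\,\frac{Z(\frac12+w)}{Z(\frac12)}=e^{O(g|w|^2)}\prod_{j\leq J_0}\Big(1+\frac{w^2}{\xi_j^2}\Big).
\end{equation}
For $w=z/\vartheta$ the first factor on the right tends to $1$, uniformly for $z$ in compact sets.

By Mirsky's inequality for the Ky Fan norms, followed by H\"older's inequality and Lemma \ref{remainder},
\[
\Big(\sum_{j\leq J_0}\big|(\vartheta_0\xi_j)^{-1}-\lambda_j(Q)^{1/2}\big|^2\Big)^{1/2}
\leq\|R_1\|_{S_2}+J_0^{1/4}\|R_2\|_{S_4}\longrightarrow0
\]
in probability. Moreover $J_0\to\infty$ in probability, by Theorem \ref{main}. Propositions \ref{spectrum} and \ref{constant} therefore show that the sequence $\big((\vartheta\xi_j)^{-2}\one_{\{j\leq J_0\}}\big)_j$ converges in law in $\ell^1$ to $(b_j^{-2})_j$. The map $\lambda\mapsto\prod_j(1+\lambda_jz^2)$ is continuous from $\ell^1$ to the space of entire functions, so the theorem follows from \eqref{product}.
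\end{proof}

\end{document}
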